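\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\Ob}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\title{On Finite-Energy Solutions of the Full Non-Abelian Chern-Simons System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The relativistic self-dual Chern-Simons system of a simple Lie algebra has one vacuum for each nilpotent orbit. Its topological, non-topological and mixed type solutions have been studied through Dunne's ansatz, which reduces it to a system of Toda type and in general misses some of the vacua. We study the unreduced system, for every simple Lie algebra. Each solution of finite energy determines two nilpotent orbits: the vacuum $\Ob$ at infinity and the generic orbit $\Ob'$ of the Higgs field. We prove that a pair $(\Ob,\Ob')$ occurs if and only if $\Ob\subset\overline{\Ob'}$. More precisely, every domain wall between two vacua can be bent into a large circle around a vortex of arbitrary multiplicity. The proof combines a monotonicity formula, the Morse theory of the superpotential and a shooting argument.
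\end{abstract}

\section{Introduction}
\subsection{Background}
Let $\g$ be a complex simple Lie algebra, $G$ its adjoint group, and $U\subset G$ a compact real form with Lie algebra $\mathfrak u$. Let $X\mapsto X^*$ be the antilinear map equal to $-1$ on $\mathfrak u$, and put $\p=i\mathfrak u$. The inner product $\langle X,Y\rangle$ is the real part of the Killing form of $X$ and $Y^*$. For $\phi\in\g$ set
\[
m(\phi)=[\phi,\phi^*],\qquad S(\phi)=[m(\phi),\phi]-\phi .
\]

The model of Lee \cite{L}, Dunne \cite{D1} and Kao-Lee \cite{KL} couples a $\mathfrak u$-valued connection $A$ on $\R^2=\C$ to a Higgs field $\phi:\C\to\g$. Write $D_j=\partial_j+A_j$, $D_z=\frac12(D_1-iD_2)$ and $D_{\bar z}=\frac12(D_1+iD_2)$. Up to a reflection and a choice of units, the self-duality equations and the energy are
\begin{equation}\label{cs}
D_{\bar z}\phi=0,\qquad [D_{\bar z},D_z]=[S(\phi),\phi^*]\qquad\mbox{in }\R^2,
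\end{equation}
\[
\mathcal E=\int_{\R^2}|D_1\phi|^2+|D_2\phi|^2+2|S(\phi)|^2 .
\]
All solutions in this paper are smooth. A \emph{vacuum} is an element $e\in\g$ with $S(e)=0$. Modulo $U$, the vacua correspond to the homomorphisms $\mathfrak{sl}_2\to\g$, and hence to the nilpotent orbits of $\g$; see \cite{D2} and Lemma \ref{flow}.

Let $E_j$ be the simple root vectors and $H_j=[E_j,E_j^*]$, so that $[H_l,E_j]=K_{jl}E_j$ with $K$ the Cartan matrix. Dunne's ansatz takes $A$ in the Cartan subalgebra and $\phi=\sum\phi^jE_j$. The functions $u_j=\ln|\phi^j|^2$ then satisfy
\begin{equation}\label{toda}
\Delta u_j+4\sum_lK_{jl}e^{u_l}\Big(1-\sum_nK_{ln}e^{u_n}\Big)=4\pi\sum_{n=1}^{N_j}\delta_{p_{jn}} .
\end{equation}
A dilation removes the factor $4$. A solution of \eqref{toda} is called topological if all $u_j$ have finite limits at infinity, non-topological if all tend to $-\infty$, and of mixed type if some behave in each way.

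For the full system \eqref{cs}, Dunne expected many classes of solutions, attached to the various vacua, and remarked that little is known rigorously \cite[Section 4.3]{D3}. We determine which classes exist.

\subsection{Previous Results}
The published existence results known to us concern \eqref{toda} or its scalar case. Yang \cite{Y} proved that topological solutions exist for every Cartan matrix and all vortex points. Non-topological solutions of the scalar equation were found by Chae and Imanuvilov \cite{CI}. In rank two there are the following results.

\medskip
\noindent{\bf Theorem A} (Ao-Lin-Wei \cite{ALW1,ALW2}). For ${\bf A}_2$, ${\bf B}_2$ and ${\bf G}_2$, system \eqref{toda} has a non-topological solution if $N_2\sum_np_{1n}=N_1\sum_np_{2n}$, or if $N_1,N_2>1$ and $|N_1-N_2|\ne1$.

\medskip
\noindent{\bf Theorem B} (Huang-Lin \cite{HL}). For ${\bf A}_2$, every entire radial solution of \eqref{toda} is topological, non-topological or of mixed type.

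\medskip
Further non-topological solutions for ${\bf A}_2$ were constructed in \cite{CKL,KuLL}, and mixed type solutions in rank two in \cite{CKLL}.

Two ideas from the literature guide our construction. First, an Abelian Chern-Simons soliton of large flux resembles a circular domain wall \cite{JLW,KLL,BG}. Second, Kronheimer \cite{Kr} showed that Nahm's equations connect two $\mathfrak{sl}_2$-embeddings exactly when their nilpotent orbits are ordered by closure. Bachas, Hoppe and Pioline \cite{BHP} interpreted these connections as flat domain walls in a supersymmetric Yang-Mills theory.

\subsection{Main Results}
Let $\Ob,\Ob'$ be nilpotent orbits. We say that a solution of \eqref{cs} has \emph{type} $(\Ob,\Ob')$ if
\begin{itemize}
\item $\phi(z)\in\Ob'$ outside a discrete set of points, and
\item the distance from $\phi(z)$ to the vacua lying in $\Ob$ tends to $0$ as $|z|\to\infty$.
\end{itemize}
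The cases $\Ob=\Ob'$, $\Ob=\{0\}$ and $\{0\}\ne\Ob\ne\Ob'$ extend the notions of topological, non-topological and mixed type solutions.

\begin{theorem}\label{thm1}
Let $\g$ be any complex simple Lie algebra. Every finite-energy solution of \eqref{cs} has a type. A finite-energy solution of type $(\Ob,\Ob')$ exists if and only if
\[
\Ob\subset\overline{\Ob'} .
\]
\end{theorem}

The existence part follows from a more precise statement. A solution is \emph{radial with winding number} $\nu\in\mathbb Z$ if, after a gauge transformation on $\R^2\setminus\{0\}$,
\begin{equation}\label{ansatz}
\phi=e^{-i\nu\theta}f(r),\qquad A=i\,a(r)\,d\theta,\qquad f(r)\in\g,\quad a(r)\in\p .
\end{equation}
No algebraic restriction is placed on $f$ or $a$. A \emph{wall from $\Ob'$ to $\Ob$} is a solution $\gamma:\R\to\g$ of $\gamma'=S(\gamma)$ which tends to a vacuum in $\Ob'$ at $-\infty$ and to a vacuum in $\Ob$ at $+\infty$. We say that a solution has \emph{holomorphic data} $\varphi$ if $\phi=\Ad(g)\varphi$ and $D_{\bar z}=g\circ\partial_{\bar z}\circ g^{-1}$ for some smooth $g:\C\to G$.

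\begin{theorem}\label{thm2}
Let $\Ob\subset\overline{\Ob'}$ and $\Ob\ne\Ob'$, and let $e\in\Ob$, $e'\in\Ob'$ be vacua. Suppose that either

(a) $\varphi=z^Ne'$ with an integer $N\ge0$; or

(b) $\Ob'$ is the principal orbit and $\varphi=\sum_jz^{N_j}E_j$ with integers $N_j\geq0$.

\noindent
Walls from $\Ob'$ to $\Ob$ exist; let $\gamma$ be any one of them. Then for every large integer $\nu$, with $\nu+N$ even in case (a), system \eqref{cs} has a radial finite-energy solution with winding number $\nu$, type $(\Ob,\Ob')$ and holomorphic data $\varphi$. As $\nu\to\infty$, its profile and energy satisfy
\[
f_\nu(\nu+x)\to\gamma(x)\ \mbox{ locally uniformly in }x,\qquad
\frac{\mathcal E_\nu}{\nu}\to2\pi\big(|e'|^2-|e|^2\big).
\]
\end{theorem}

Every nilpotent orbit lies in the closure of the principal one. So by case (b) and Yang's theorem, Dunne's Higgs field, with any multiplicities at the origin, can be joined to \emph{every} vacuum of the theory.

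The same method extends the trichotomy of Theorem B to the full system.

\begin{theorem}\label{thm3}
Every radial solution of \eqref{cs} on $\R^2$ with winding number $\nu\ge2$ has finite energy. It therefore has one of the types in Theorem \ref{thm1}.
\end{theorem}

\begin{remark}
Let $\Ob_J$ be the orbit of $\sum_{j\in J}E_j$. Dunne's ansatz can only produce the types $(\Ob_J,\Ob_{J'})$ with $J\subset J'$. The five nilpotent orbits of ${\bf G}_2$ form a chain \cite{CM}, so there are fifteen types, and the ansatz allows nine of them.

Some further types come from applying the ansatz inside a semisimple subalgebra. However, if $J\ne J'$, the resulting vacuum commutes with a non-zero semisimple element. Hence no such reduction gives a type with $\Ob$ distinguished and $\Ob\ne\Ob'$. One example is the type (subregular, principal) for ${\bf G}_2$, whose existence is part of Theorem \ref{thm1}.
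\end{remark}

\begin{remark}
In Theorem \ref{thm2} all vortex points coincide. Whether arbitrary vortex points can be prescribed for every type is not settled here.
\end{remark}

\subsection{Sketch of the Proof}
The solution has three parts. For $r<\nu$ it is close to a topological vortex in the vacuum $\Ob'$. Near $r=\nu$ it follows the wall $\gamma$. For $r>\nu$ it stays close to the vacuum $\Ob$.

The interior part is obtained by the contraction principle. Its value near $r=\nu$ can be prescribed, up to a small error, in a compact subset of $\Ob'$. The difficulty lies in the exterior part. If $\Ob\neq\{0\}$, the vacuum has growing massive modes. It also has massless modes, which decay at best like powers of $r$.

We avoid a linear analysis in this region. The map $S$ is the gradient of a Morse-Bott function $W$, and the quantity
\[
\Xi=\tfrac14|a-\nu m(f)|^2+(r^2-\nu^2)\big(W(e)-W(f)\big)
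\]
decreases while $f$ is near the vacuum. As long as $\Xi>-1$, the solution cannot leave a neighbourhood of the vacuum. If $\Xi$ reaches $-1$, then $f$ has a non-zero unstable component. We shoot from a disc in $\Ob'$ transverse to the stable manifold. A degree argument in the manner of Wa\.zewski \cite{W} gives a solution with $\Xi>-1$ for all large $r$, and the decrease of $\Xi$ bounds its energy.

Section \ref{s2} contains the preliminaries. The interior problem is solved in Section \ref{s3}. Theorem \ref{thm2} is proved in Section \ref{s4}, and Theorems \ref{thm1} and \ref{thm3} in Section \ref{s5}.

\section{Preliminaries}\label{s2}
We use the standard facts that there are finitely many nilpotent orbits, that each is a locally closed cone, and that the nilpotent elements are the common zeros of the homogeneous invariant polynomials of positive degree \cite{CM}.

The adjoint of $\ad X$ is $\ad X^*$. Hence
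\begin{equation}\label{adj}
\langle s,[\psi,\phi^*]\rangle=\langle[s,\phi],\psi\rangle\qquad\mbox{for }s\in\p .
\end{equation}
By the Jacobi identity, $[S(\phi),\phi^*]\in\p$. By \eqref{adj}, $S$ is the gradient of the $U$-invariant function
\[
W(\phi)=\tfrac14|m(\phi)|^2-\tfrac12|\phi|^2,
\]
and $\langle S,\phi\rangle=|m|^2-|\phi|^2$. In particular $W(e)=-\frac14|e|^2$ at a vacuum.

For $s\in\p$ define
\[
L_\phi s=[\phi^*,[\phi,s]]+[\phi,[\phi^*,s]],\qquad
M_\phi s=2\frac{d}{d\epsilon}\Big|_{\epsilon=0}[S(\phi_\epsilon),\phi_\epsilon^*],
\]
where $\phi_\epsilon=\Ad(e^{\epsilon s})\phi$. Then $L_\phi s$ is the derivative of $m(\phi_\epsilon)$, and $\langle L_\phi s,t\rangle=2\langle[s,\phi],[t,\phi]\rangle$ for $s,t\in\p$. The operator $M_\phi$ is symmetric, because $[\p,\p]\subset\mathfrak u$ and $W$ is $U$-invariant. Moreover $\langle M_\phi s,s\rangle=2\frac{d^2}{d\epsilon^2}W(\phi_\epsilon)$ at $\epsilon=0$. Carrying out the differentiation gives, with $\chi=[s,\phi]$,
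\begin{equation}\label{Mform}
\langle M_\phi s,s\rangle=|L_\phi s|^2+4\langle[m,\chi]-\chi,\chi\rangle\qquad\mbox{if }[s,m]=0 .
\end{equation}

\subsection{Vacua and Domain Walls}
This subsection follows the familiar Morse theory of the moment map; compare \cite{N,Kr}.

\begin{lemma}\label{growth}
There are constants $c,C>0$ such that $|m(\phi)|\ge c|\phi|^2$ for nilpotent $\phi$, and $|\phi|\le C(1+|S(\phi)|)$ for all $\phi$.
\end{lemma}
\begin{proof}
An element with $m=0$ is semisimple. So the first inequality holds, by compactness, in a conical neighbourhood of the nilpotent cone.

Suppose that $|\phi_n|/(1+|S(\phi_n)|)\to\infty$. A homogeneous invariant polynomial $p$ satisfies $dp_\phi(S)=-(\deg p)\,p(\phi)$. Hence $p(\phi_n/|\phi_n|)\to0$ when $\deg p>0$, and $\phi_n$ enters that neighbourhood. Then $|S(\phi_n)||\phi_n|\ge c^2|\phi_n|^4-|\phi_n|^2$, a contradiction.
\end{proof}

Let $e$ be a vacuum and $h=m(e)$, so that $[h,e]=e$. Under the algebra spanned by $e,h,e^*$ we decompose $\g=\bigoplus\g_{n,k}$. Here $n\in\frac12\mathbb N_0$ is the spin, and $k\in\{-n,-n+1,\dots,n\}$ is the eigenvalue of $\ad h$. On $\g_{n,k}$, the complex linear extension of $L_e$ equals $n(n+1)-k^2$. Put
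\[
\mathfrak q_e=\p\cap\bigoplus_{|k|<n}\g_{n,k}.
\]

\begin{lemma}\label{hess}
Let $\mathcal H$ be the Hessian of $W$ at $e$. There is an orthogonal $\mathcal H$-invariant decomposition $\g=V_0\oplus V_+\oplus V_-$ with
\[
V_0=[\mathfrak u,e]=\ker\mathcal H,\qquad V_0\oplus V_+=[\g,e],\qquad \mathcal H>0\mbox{ on }V_+,\qquad \mathcal H\le-1\mbox{ on }V_- .
\]
The orthogonal projection onto $V_+$ of $[s,e]$ defines an isomorphism $\mathfrak q_e\to V_+$. Finally, $M_e=L_e^2-(\ad h)^2\ge0$.
\end{lemma}
\begin{proof}
We have $\mathcal H\psi=[[\psi,e^*]+[e,\psi^*],e]+[h,\psi]-\psi$. On $V_-:=\ker\ad e^*$ this equals $[h,\psi]-\psi$, with eigenvalues $-n-1$. The orthogonal complement of $V_-$ is $[\g,e]$, and $\mathcal H$ vanishes on $[\mathfrak u,e]$.

For $s\in\p$ we get $\mathcal H[s,e]=[(L_e+\ad h)s,e]$. Since $2\ad e^*\ad e=L_e-\ad h$,
\[
\langle M_es,s\rangle=2\langle\mathcal H[s,e],[s,e]\rangle=\langle(L_e^2-(\ad h)^2)s,s\rangle .
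\]
On $\g_{n,k}$ the last operator equals $(n^2-k^2)((n+1)^2-k^2)$, which is positive for $|k|<n$. An element of $\p$ orthogonal to $\mathfrak q_e$ has the form $s=\sigma+\sigma^*$ with $[\sigma,e]=0$, and then $[s,e]=[\sigma^*-\sigma,e]\in[\mathfrak u,e]$. Thus $[\g,e]=[\mathfrak u,e]\oplus[\mathfrak q_e,e]$, and the lemma follows.
\end{proof}

Write $Ue=\Ad(U)e$. By Lemmas \ref{growth} and \ref{hess}, the vacua form finitely many $U$-orbits, each a non-degenerate critical manifold of $W$.

Let $\T_\eta=\{\phi:\dist(\phi,Ue)<\eta\}$. For small $\eta$, a point of $\overline{\T_{2\eta}}$ has the form $\Ad(g)(e+x_++x_-)$ with $g\in U$ and $x_\pm\in V_\pm$. The component $x_+$ defines a section over $\overline{\T_{2\eta}}$ of a vector bundle with fibre $V_+$. By Taylor's formula we can fix $\eta,c_0>0$ such that in $\overline{\T_{2\eta}}$
\begin{equation}\label{tube}
|S|\ge c_0\dist(\cdot,Ue),\qquad W(e)-W\le\tfrac34|S|^2,\qquad W>W(e)\ \Rightarrow\ x_+\ne0 .
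\end{equation}
The second inequality uses $\mathcal H\le-1$ on $V_-$.

Let $\Phi_x$ be the flow of $\gamma'=S(\gamma)$. It preserves each nilpotent orbit. We use the stable manifold theorem for non-degenerate critical manifolds \cite{HPS}. The local stable and unstable manifolds of $Ue$ are tangent at $e$ to $V_0\oplus V_-$ and $V_0\oplus V_+$. The stable manifold of the point $e$ is tangent to $V_-$. For small $\eta$, a forward trajectory which stays in $\overline{\T_{2\eta}}$ lies in the local stable manifold.

\begin{lemma}\label{flow}
Each nilpotent orbit $\Ob'$ contains exactly one $U$-orbit of vacua $Ue'$, and this is the limit set of $\Phi_x$ on $\Ob'$ as $x\to-\infty$, uniformly on compact sets. Every wall starting from $\Ob'$ lies in $\Ob'$. If $\Ob\subset\overline{\Ob'}$, there is a wall from $\Ob'$ to $\Ob$.
\end{lemma}
\begin{proof}
By Lemma \ref{growth}, $W$ is proper and bounded below on the nilpotent cone. So every backward trajectory in the cone converges to a vacuum $e''$.

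Let $\Ob''$ be the orbit of $e''$. By Lemma \ref{hess}, $Ue''$ is a non-degenerate local minimum of $W|_{\Ob''}$. Hence a neighbourhood of $Ue''$ in $\Ob''$ lies in the unstable manifold. The two have the same dimension, so they coincide near $Ue''$. Every trajectory issuing from $e''$ therefore lies in $\Ob''$.

Thus $\Ob'$ is the disjoint union of the open basins of the $U$-orbits of vacua which it contains. Since $\Ob'$ is connected, there is exactly one. The convergence is uniform on compact sets because $Ue'$ has arbitrarily small backward invariant neighbourhoods in $\Ob'$.

Let $e\in\Ob$ be a vacuum and $Z$ its stable manifold. Since $\g=[\g,e]\oplus V_-$, the set $\Ad(G)Z$ contains a neighbourhood of $e$. If $e\in\overline{\Ob'}$, then $Z$ meets $\Ob'$, and the trajectory through a point of $Z\cap\Ob'$ is a wall.
\end{proof}

\subsection{Behaviour at Infinity}
For a solution of \eqref{cs} we have $(D_1^2+D_2^2)\phi=2[[S,\phi^*],\phi]$. With \eqref{adj} this gives
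\begin{equation}\label{boch}
\tfrac12\Delta|\phi|^2=|D_1\phi|^2+|D_2\phi|^2+2|S|^2+2|m|^2-2|\phi|^2 .
\end{equation}
Also, $p(\phi)$ is an entire function for every invariant polynomial $p$.

\begin{proposition}\label{type}
Every finite-energy solution has a type $(\Ob,\Ob')$, and $\Ob\subset\overline{\Ob'}$.
\end{proposition}
\begin{proof}
By Lemma \ref{growth}, the integrals of $|\phi|^2$ over unit discs are bounded. By \eqref{boch}, $\Delta|\phi|^2\ge-4|\phi|^2$. Hence $\phi$ is bounded, and so is the curvature.

On any disc of radius $2$, the connection is therefore bounded in the radial gauge. The first equation of \eqref{cs} then gives a uniform $C^{1/2}$ bound for $\phi$ on the concentric unit disc. So $|S(\phi)|$ is uniformly continuous and square integrable, and it tends to $0$ at infinity. The exterior of a disc is connected, so $\phi$ approaches a single $U$-orbit of vacua. Let $\Ob$ be the nilpotent orbit containing it.

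If $p$ is a homogeneous invariant polynomial of positive degree, the entire function $p(\phi)$ tends to $0$, and so vanishes. Thus $\phi$ is nilpotent everywhere. Locally $\phi$ is $G$-conjugate to a holomorphic map. Hence the preimage of the closure of an orbit is either $\C$ or discrete.

Choose $\Ob'$ with uncountable preimage. Then $\phi(\C)\subset\overline{\Ob'}$, and each orbit in $\overline{\Ob'}\setminus\Ob'$ has discrete preimage. Letting $|z|\to\infty$ gives $\Ob\subset\overline{\Ob'}$.
\end{proof}

\subsection{The Radial System}
Under \eqref{ansatz}, system \eqref{cs} becomes
\begin{equation}\label{ode}
rf'=-\nu f+[a,f],\qquad a'=2r[S(f),f^*],
\end{equation}
and the energy density is $2|f'|^2+2|S(f)|^2$. Put $\alpha=a-\nu m(f)$. The first equation gives $r\,m(f)'=2\nu[S,f^*]+L_f\alpha$. So \eqref{ode} is equivalent to
\begin{equation}\label{ode2}
rf'=\nu S+[\alpha,f],\qquad r\alpha'=2(r^2-\nu^2)[S,f^*]-\nu L_f\alpha .
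\end{equation}
A solution can be continued as long as $f$ stays bounded. For $\nu>0$, since $L_f\ge0$,
\begin{equation}\label{alpha}
|\alpha|'\le C|r-\nu|\,|S|\,|f|\qquad\mbox{for }r\ge\nu/2 .
\end{equation}

\begin{lemma}[Monotonicity formula]\label{mono}
For $c\in\R$ let $\Xi=\frac14|\alpha|^2+(r^2-\nu^2)(c-W(f))$. Then
\begin{equation}\label{Xi}
r\Xi'=2r^2(c-W(f))-\nu(r^2-\nu^2)|S|^2-\nu|[\alpha,f]|^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{ode2} and \eqref{adj},
\begin{align*}
r\big(\tfrac14|\alpha|^2\big)'&=(r^2-\nu^2)\langle S,[\alpha,f]\rangle-\nu|[\alpha,f]|^2,\\
rW(f)'&=\nu|S|^2+\langle S,[\alpha,f]\rangle .
\end{align*}
The mixed terms cancel in $r\Xi'$.
\end{proof}

\subsection{The Vortex Core}
We treat the two cases of Theorem \ref{thm2} together. In case (a) there is a single index, and we put $E_1=e'$, $H_1=m(e')$, $K=(1)$ and $N_1=N$. In both cases $\varphi=\sum z^{N_j}E_j$, $[E_j,E_l^*]=\delta_{jl}H_j$, and $K_{jl}\le0$ for $j\ne l$.

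Let $\mathfrak a$ be the real span of the $H_j$, and define $\lambda_j$ on $\mathfrak a$ by $[X,E_j]=\lambda_j(X)E_j$. Let $w^\infty=K^{-1}(1,\dots,1)^t$, which has positive entries. After conjugating by $U$ we may assume
\[
e'=\sum_j\sqrt{w_j^\infty}\,E_j,\qquad h':=m(e')=\sum_jw_j^\infty H_j .
\]
Split $\p=\p_0\oplus\p_1\oplus\p_2$ orthogonally, where $\p_0$ is the centralizer of $e'$ in $\p$ and $\p_0\oplus\p_1$ is the centralizer of $h'$ in $\p$. In case (b), $\p_0=0$ and $\p_1=\mathfrak a$. In both cases $\mathfrak a\subset\p_1$, and $\p_0\oplus\p_1$ commutes with $\mathfrak a$. By Lemma \ref{hess}, $M_{e'}\ge4$ on $\p_1$.

The next lemma is the radial version of Yang's theorem \cite{Y}.

\begin{lemma}\label{core}
System \eqref{toda} with all $p_{jn}=0$ has a radial solution such that $u_j-\ln w_j^\infty$ and $u_j'$ are $O(e^{-r})$ at infinity.
\end{lemma}
\begin{proof}
Choose radial functions $\bar u_j$, smooth for $r>0$, equal to $2N_j\ln r$ near $0$ and to $\ln w_j^\infty$ for $r\ge1$. Write $u_j=\bar u_j+2\lambda_j(v)$ with $v:\R^2\to\mathfrak a$, and let $m=\sum e^{u_j}H_j$. Then \eqref{toda} is the Euler-Lagrange equation of
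\[
\int_{\R^2}\tfrac12|\nabla v|^2+\tfrac12|m-h'|^2-\langle q_0,v\rangle ,
\]
where $q_0$ is smooth, radial and supported in the unit disc.

Let $v$ be radial and $P=\int|m-h'|^2$. There is $r_0\in[1,C(1+P)^{1/2}]$ with $|v(r_0)|\le1$. Hence $|\int\langle q_0,v\rangle|\le C+C\|\nabla v\|_2\ln^{1/2}(2+P)$. Along a radial minimizing sequence, $\|\nabla v\|_2$, $P$ and the local $H^1$ norms are therefore bounded, and a radial minimizer exists.

The minimizer is smooth, and it is uniformly continuous for $r\ge1$. So $P<\infty$ forces $v\to0$. Since $M_{e'}\ge4$ on $\mathfrak a$, the maximum principle and elliptic estimates give the decay.
\end{proof}

Put $w_j=e^{u_j}$. Define $b(r),\xi\in\mathfrak a$ by $\lambda_j(b)=ru_j'/2$ and $\lambda_j(\xi)=N_j$. Then
\[
\phi_0=\sum_j\sqrt{w_j}\,e^{iN_j\theta}E_j,\qquad A_0=i(b-\xi)\,d\theta
\]
is a smooth solution of \eqref{cs} with holomorphic data $\varphi$. We call it the \emph{core}. We write $D^0$ and $\Delta_0$ for its covariant derivative and Laplacian, and $f_0=\sum\sqrt{w_j}E_j$. Note that $b$ is bounded and $rf_0'=[b,f_0]$. Also $|f_0-e'|+|b|/r+|D^0\phi_0|=O(e^{-r})$ at infinity.

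The operator $M_{f_0}$ is symmetric and vanishes on $\p_0$. It commutes with $\Ad(e^{ith'})$, because this map only changes the phase of $f_0$. So it preserves each $\p_l$.

\begin{lemma}[Non-degeneracy]\label{nondeg}
If $s:\R^2\to\p_1$ is radial, decays exponentially and solves $\Delta s=M_{f_0}s$, then $s=0$.
\end{lemma}
\begin{proof}
Let $y_j=1+ru_j'-2r\big(1-\sum_lK_{jl}w_l\big)$. Then $y_j\to1$ at infinity, and \eqref{toda} gives
\[
y_j'=2\sum_lK_{jl}w_ly_l-2 .
\]
Suppose $r>0$ is the largest radius at which some $y_j$ vanishes. At that point $y_j'\le-2$, although $y_j>0$ to the right. This is impossible, so all $y_j$ are positive.

Write $\chi=[s,f_0]=\sum_j\chi_j$ with $\chi_j=\sqrt{w_j}[s,E_j]$. Since $s$ commutes with $b$,
\[
(2r|\chi|^2)'=2|\chi|^2+2r\langle s',L_{f_0}s\rangle+4\langle[b,\chi],\chi\rangle .
\]
Together with \eqref{Mform}, this yields
\[
r\big(|s'|^2+\langle M_{f_0}s,s\rangle\big)=r|s'+L_{f_0}s|^2+2\sum_jy_j|\chi_j|^2-(2r|\chi|^2)' .
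\]
The left side has integral zero over $(0,\infty)$, by the equation for $s$. Hence $\chi=0$, and $s\in\p_0\cap\p_1=\{0\}$.
\end{proof}

\subsection{Invertibility of the Linearized Operator}
Let $\nu$ be as in Theorem \ref{thm2} and put $\zeta=\xi+\nu h'$. Then $\ad\zeta$ has integer eigenvalues, and
\[
\phi_0(re^{i\theta})=e^{-i\nu\theta}\Ad(e^{i\theta\zeta})f_0(r).
\]
Call a $\p$-valued function \emph{equivariant} if $s(re^{i\theta})=\Ad(e^{i\theta\zeta})s(r)$. Let $s^\perp$ be the component of $s$ in $\p_1\oplus\p_2$. On the disc $B_R$ we use the weight $\omega=\cosh(r/8)/\cosh(R/8)$, which satisfies $\Delta\omega\le\omega/32$, and the norms
\[
\|s\|_*=\sup|s|+\sup\frac{|s^\perp|+|D^0s|}{\omega},\qquad \|q\|_{**}=\sup\frac{|q|}{\omega}.
\]

\begin{lemma}\label{linear}
Let $\nu$ be large and $\nu/2\le R\le\nu$. For every continuous equivariant $q$ and every $s_0\in\p$, the problem
\[
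\Delta_0s-M_{\phi_0}s=q\ \mbox{ in }B_R,\qquad s(R)=s_0
\]
has a unique equivariant solution $s\in W^{2,4}(B_R)$. It satisfies $\|s\|_*\le C(\|q\|_{**}+|s_0|)$, with $C$ independent of $\nu$ and $R$.
\end{lemma}
\begin{proof}
By the Fredholm alternative, it suffices to prove the estimate. Put $Y=\|q\|_{**}+|s_0|$. The equation reads
\[
s''+\frac{s'}r-\Big(\frac{(\ad(\nu h'+b))^2}{r^2}+M_{f_0}\Big)s=q ,
\]
and it splits according to $\p=\p_0\oplus\p_1\oplus\p_2$.

On $\p_0$ the equation is $\Delta s=q$. Integration gives $|s'|\le CY\omega$ and $|s|\le CY$.

On $\p_2$ the eigenvalues of $\ad h'$ have modulus at least $1/2$, and $M_{f_0}\ge-Ce^{-r}$. For large $\nu$ and $r\le\nu$, the operator in brackets is therefore at least
\[
\frac{(\nu/2-C)^2}{r^2}-Ce^{-r}\ge\frac{\nu^2}{8r^2}\ge\frac18 .
\]
Thus $\Delta|s|\ge\frac18|s|-|q|$ where $s\ne0$. Equivariance gives $s(0)=0$. The maximum principle yields $|s|\le CY\omega$.

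On $\p_1$ the equation is $\Delta s-M_{f_0}s=q$, and the operator does not depend on $\nu$. Fix $r_1$ such that $M_{f_0}\ge2$ on $\p_1$ for $r\ge r_1$. The maximum principle gives
\[
|s(r)|\le Y\omega(r)+|s(r_1)|e^{-(r-r_1)}\qquad\mbox{for }r_1\le r\le R .
\]
We claim that $\sup_{B_{r_1}}|s|\le CY\omega(r_1)$ for large $R$. If not, divide a sequence of counterexamples by this supremum and let $R\to\infty$. The limit is a non-zero, exponentially decaying radial solution of $\Delta s=M_{f_0}s$, contrary to Lemma \ref{nondeg}. Hence $|s|\le CY\omega$.

Finally, the coefficients of $\Delta_0-M_{\phi_0}$ are uniformly bounded. The boundary values have $C^2$ norm at most $C|s_0|$, since $|\zeta|\le CR$. Local $W^{2,4}$ estimates on unit discs then give $|D^0s^\perp|\le CY\omega$.
\end{proof}

\section{A Nonlinear Interior Problem}\label{s3}
\begin{proposition}\label{interior}
There is $\delta>0$ with the following property. Fix $X_0>0$, let $\nu$ be large, and put $R=\nu-X_0$. For each $s_0\in\p$ with $|s_0|\le\delta$ there is a smooth solution of \eqref{cs} on $B_R$, with holomorphic data $\varphi$, which is radial with winding number $\nu$. The pair $(f(R),a(R))$ depends continuously on $s_0$, and
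\begin{gather}
f(R)=\Ad(e^{s_0})e'+O(e^{-R}),\label{i1}\\
|f|\le C,\qquad |f'|+|S(f)|\le C(\omega+e^{-r})\qquad\mbox{on }(0,R],\label{i2}\\
|\alpha|\le C\qquad\mbox{on }[\nu/2,R].\label{i3}
\end{gather}
The constants may depend on $X_0$, but not on $\nu$ or $s_0$.
\end{proposition}
\begin{proof}
We apply a complex gauge transformation to the core:
\[
\phi=\Ad(e^s)\phi_0,\qquad D_{\bar z}=e^s\circ D^0_{\bar z}\circ e^{-s},\qquad D_z=e^{-s}\circ D^0_z\circ e^{s},
\]
with $s:B_R\to\p$ equivariant. This is a unitary connection, and $D_{\bar z}\phi=0$.

Let $F_0=[D^0_{\bar z},D^0_z]$. Using $4D^0_{\bar z}D^0_z=\Delta_0+2\ad F_0$, we compute
\begin{align*}
[D_{\bar z},D_z]&=\Ad(e^s)\big(F_0+D^0_{\bar z}(e^{-2s}D^0_ze^{2s})\big)\\
&=\cosh(\ad s)F_0+\frac{\sinh(\ad s)}{2\ad s}\,\Delta_0s+Q(s)(D^0_zs,D^0_{\bar z}s),
\end{align*}
where $Q(s)$ is bilinear and smooth in $s$. The second equation of \eqref{cs} thus becomes
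\[
\Delta_0s=\frac{2\ad s}{\sinh(\ad s)}\Big([S(\phi),\phi^*]-\cosh(\ad s)F_0-Q(s)(D^0_zs,D^0_{\bar z}s)\Big).
\]
The part of the right side without derivatives has linearization $M_{\phi_0}s$. It vanishes for $s\in\p_0$, because $\p_0$ commutes with $\phi_0$ and $F_0$. Hence the equation has the form
\[
\Delta_0s-M_{\phi_0}s=\mathcal N(s):=T(\phi_0,s)s^\perp+\tilde Q(s)(D^0_zs,D^0_{\bar z}s),
\]
with $T$ and $\tilde Q$ smooth and $T(\phi_0,0)=0$. The map $\mathcal N$ preserves equivariance. In the unit ball of $\|\cdot\|_*$ it satisfies
\[
\|\mathcal N(s)-\mathcal N(\tilde s)\|_{**}\le C(\|s\|_*+\|\tilde s\|_*)\|s-\tilde s\|_* .
\]
By Lemma \ref{linear} and the contraction principle, for $|s_0|\le\delta$ there is a solution with $s(R)=s_0$ and $\|s\|_*\le C|s_0|$. It depends continuously on $s_0$ in $C^1$, and it is smooth by elliptic regularity.

Apply the gauge transformation $e^{-i\theta\zeta}$. Then $\phi=e^{-i\nu\theta}f(r)$, and the coefficients of $dr$ and $d\theta$ in $A$ depend only on $r$. Since $A-A_0=O(|D^0s|)$ in the original gauge,
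\[
f=\Ad(e^{s(r)})f_0=e'+O(\omega+e^{-r}),\qquad a=\nu h'+b+O(r\omega).
\]
Also $|D\phi|\le C(|D^0s|+|D^0\phi_0|)$. A further gauge transformation, depending only on $r$ and equal to $1$ at $r=R$, removes the $dr$ component of $A$. It does not change $|f|$, $|S|$, $|D\phi|$ or $|\alpha|$.

This proves \eqref{i1} and \eqref{i2}. It also shows that $|\alpha(\nu/2)|\le C\nu(\omega(\nu/2)+e^{-\nu/2})\to0$. Integrating \eqref{alpha} with the help of \eqref{i2} gives \eqref{i3}.
\end{proof}

Any continuation of $(f,a)$ by \eqref{ode} to $(0,\infty)$ is a smooth solution on $\R^2$. It still has holomorphic data $\varphi$. Indeed, the complex gauge transformation $g(r)$ which relates it to the core solves the linear equation $rg'=ag-g(\nu h'+b)$, and so extends to all $r>0$. In particular $f(r)\in\Ob'$ for all $r>0$.

\section{Proof of Theorem \ref{thm2}}\label{s4}
Walls exist by Lemma \ref{flow}. Fix a wall $\gamma$; we may assume that $e=\gamma(+\infty)$. Put $c=W(e)$, and let $\eta,c_0$ be as in \eqref{tube}. We choose constants $\rho$, $X_1$, $X_0$ in this order, and then take $\nu$ large.

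\medskip
\noindent{\bf Step 1. A transverse disc.}
Let $\B=\{t\in\mathfrak q_e:|t|\le\rho\}$, and define $\psi:\B\to\Ob'$ by $\psi(t)=\Ad(e^t)\gamma(X_1)$. For small $\rho$, and then large $X_1\ge6$, the following hold.
\begin{itemize}
\item[(i)] $\psi(\B)\subset\T_\eta$, and $c-W\le c_0\eta^2/16$ on $\psi(\B)$.
\item[(ii)] $W>c$ on $\psi(\partial\B)$.
\item[(iii)] In a trivialization near $e$, the map $x_+\circ\psi:\B\to V_+$ has Brouwer degree $\pm1$.
\item[(iv)] $\psi(t)$ lies in the local stable manifold of $Ue$ only for $t=0$.
\end{itemize}
Indeed, by Lemma \ref{hess}, $W(\Ad(e^t)e)\ge c+c_1|t|^2$ for small $t\in\mathfrak q_e$, with $c_1>0$. Moreover $t\mapsto x_+(\Ad(e^t)e)$ has invertible differential at $0$. Since $\psi$ tends to $t\mapsto\Ad(e^t)e$ in $C^1$ as $X_1\to\infty$, we obtain (i)--(iii).

Near $e$, the stable manifold is the zero set of a $C^1$ map into $V_+$ whose differential at $e$ is the orthogonal projection. Its composition with $\psi$ is injective and vanishes at $t=0$. This gives (iv).

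\medskip
\noindent{\bf Step 2. Crossing the wall.}
By Lemma \ref{hess}, the map $(g,s)\mapsto\Ad(ge^s)e'$ identifies a neighbourhood of the zero section in $U\times_{U_{e'}}\mathfrak q_{e'}$ with a neighbourhood of $Ue'$ in $\Ob'$. Here $U_{e'}$ is the stabilizer of $e'$. By Lemma \ref{flow}, and because $\B$ is contractible, we can choose $X_0$ so large that
\[
\Phi_{-X_0-X_1}(\psi(t))=\Ad\big(g(t)e^{s_0(t)}\big)e',\qquad g(t)\in U,\quad |s_0(t)|\le\delta,
\]
with $g$ and $s_0$ continuous on $\B$.

Let $(f_t,a_t)$ be the solution of Proposition \ref{interior} with boundary value $s_0(t)$, conjugated by $g(t)$ and continued by \eqref{ode}. It depends continuously on $t$. Put $R_1=\nu+X_1$.

On $[\nu-X_0,R_1]$, as long as $f_t$ stays in a fixed compact set, \eqref{i3} and \eqref{alpha} give $|\alpha_t|\le C$. Then \eqref{ode2} gives $f_t'=S(f_t)+O(1/\nu)$. By \eqref{i1} and Gronwall's inequality, the solution exists up to $R_1$, and
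\begin{equation}\label{arrive}
f_t(R_1)=\psi(t)+O(1/\nu),\qquad|\alpha_t(R_1)|\le C,
\end{equation}
uniformly in $t$. Let $\Xi_t$ be the function of Lemma \ref{mono}. We have $\nu X_1\le R_1^2-\nu^2\le3\nu X_1$. So (i) and (ii) give, for large $\nu$,
\begin{equation}\label{budget}
\Xi_t(R_1)\le C+\tfrac15c_0\eta^2\nu X_1\ \mbox{ on }\B,\qquad \Xi_t(R_1)<-1\ \mbox{ on }\partial\B .
\end{equation}

\medskip
\noindent{\bf Step 3. Confinement.}
For $0<X\le\nu$ and $r\ge\nu+X$ we have
\begin{equation}\label{elem}
\nu(r^2-\nu^2)\ge\tfrac12Xr^2 .
\end{equation}
Suppose that $r\ge R_1$ and $f_t(r)\in\overline{\T_{2\eta}}$. Since $X_1\ge6$, it follows from \eqref{Xi}, \eqref{tube} and \eqref{elem} that
\begin{equation}\label{diss}
-r\Xi_t'\ge\tfrac12\nu(r^2-\nu^2)|S|^2+\nu|[\alpha_t,f_t]|^2 .
\end{equation}
We have $r^2-\nu^2\ge\nu X_1$ and $\sqrt{r^2-\nu^2}\ge X_1$. The arithmetic-geometric mean inequality and \eqref{ode2} therefore give
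\begin{equation}\label{cost}
\begin{split}
-r\Xi_t'&\ge\tfrac14\nu(r^2-\nu^2)|S|^2+\nu\sqrt{r^2-\nu^2}\,|S|\,|[\alpha_t,f_t]|\\
&\ge\tfrac14\nu X_1|S|\,r|f_t'| .
\end{split}
\end{equation}

Let $\tau(t)\in[R_1,\infty]$ be the first radius $r\geq R_1$ at which $\Xi_t\le-1$. We claim that $f_t$ exists and stays in $\T_{2\eta}$ up to $\tau(t)$. Otherwise it passes from $\T_\eta$ to $\partial\T_{2\eta}$ while $\Xi_t\ge-1$. In doing so it covers a distance at least $\eta$ in the region where $|S|\ge c_0\eta$. By \eqref{cost}, $\Xi_t$ decreases by at least $\frac14c_0\eta^2\nu X_1$. This contradicts \eqref{budget} for large $\nu$.

\medskip
\noindent{\bf Step 4. Shooting.}
We show that $\tau(t)=\infty$ for some $t\in\B$. Suppose not. At $r=\tau(t)$ we have $\Xi_t<0$, hence $W(f_t)>c$. It follows that $x_+(f_t(\tau(t)))\ne0$ by \eqref{tube}, and that $\Xi_t'(\tau(t))<0$ by \eqref{Xi}. The second fact implies that $\tau$ is continuous on $\B$.

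If $\Ob=\{0\}$, then $V_+=0$, and we already have a contradiction. Otherwise consider the homotopy
\[
H(t,\sigma)=f_t\big((1-\sigma)R_1+\sigma\tau(t)\big)\in\T_{2\eta},\qquad(t,\sigma)\in\B\times[0,1].
\]
The pull-back by $H$ of the bundle with fibre $V_+$ is trivial. So $x_+\circ H$ is a homotopy of maps $\B\to V_+$. It has no zero on $\partial\B$, because $\tau=R_1$ there by \eqref{budget}. At $\sigma=0$ its degree is $\pm1$, by (iii) and \eqref{arrive}. At $\sigma=1$ it has no zero at all. This is a contradiction.

Choose $t_\nu$ with $\tau(t_\nu)=\infty$, and write $f_\nu,\alpha_\nu,\Xi_\nu$ for the corresponding quantities. The solution is entire, $f_\nu\in\T_{2\eta}$ on $[R_1,\infty)$, and $\Xi_\nu>-1$ there. For $r\ge\nu$, \eqref{ode2} bounds the energy density by $6|S|^2+4r^{-2}|[\alpha_\nu,f_\nu]|^2$. Integrating \eqref{diss} and using \eqref{elem}, we get for $X_1\le X\le\nu$
\begin{equation}\label{tail}
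\frac X4\int_{\nu+X}^\infty|S|^2\,r\,dr+\nu\int_{\nu+X}^\infty|[\alpha_\nu,f_\nu]|^2\,\frac{dr}r\le\Xi_\nu(\nu+X)+1 .
\end{equation}
Hence the energy is finite, and by Proposition \ref{type} the solution has a type. Its generic orbit is $\Ob'$, and the only vacua in $\overline{\T_{2\eta}}$ are those of $Ue$. So the type is $(\Ob,\Ob')$.

\medskip
\noindent{\bf Step 5. The limit $\nu\to\infty$.}
The functions $f_\nu$ are uniformly bounded. By \eqref{i3} and \eqref{alpha}, $|\alpha_\nu|\le C_X$ on $[\nu-X,\nu+X]$ for each fixed $X$.

Suppose $t_\nu\to t_*$ along a subsequence. By \eqref{ode2} and \eqref{arrive}, $f_\nu(\nu+x)\to\Phi_{x-X_1}(\psi(t_*))$ in $C^1_{loc}(\R)$. The limit stays in $\overline{\T_{2\eta}}$ for $x\ge X_1$, so $t_*=0$ by (iv). Thus $f_\nu(\nu+\cdot)\to\gamma$ in $C^1_{loc}(\R)$.

Fix $X\ge X_0+X_1$. The energy in the annulus $|r-\nu|\le X$, divided by $\nu$, tends to
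\[
8\pi\int_{-X}^X|S(\gamma)|^2\,dx=8\pi\big(W(\gamma(X))-W(\gamma(-X))\big).
\]
By \eqref{i2}, the energy in $r\le\nu-X$ is at most $C+C\nu e^{-X/4}$. Finally,
\[
\Xi_\nu(\nu+X)\le C_X+3\nu X\big(c-W(\gamma(X))+o(1)\big).
\]
So by \eqref{tail} the energy in $r\ge\nu+X$ is at most $C_X+C\nu\big(c-W(\gamma(X))+o(1)\big)$. Letting $\nu\to\infty$ and then $X\to\infty$, we obtain
\[
\mathcal E_\nu/\nu\to8\pi\big(W(e)-W(e')\big)=2\pi\big(|e'|^2-|e|^2\big).
\]
This proves Theorem \ref{thm2}. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}\label{s5}
\noindent{\bf Proof of Theorem \ref{thm1}.}
Proposition \ref{type} gives the first assertion and the necessity of $\Ob\subset\overline{\Ob'}$. If this inclusion holds and $\Ob\ne\Ob'$, Theorem \ref{thm2}(a) provides solutions of type $(\Ob,\Ob')$. If $\Ob=\Ob'\ne\{0\}$, the core of case (a) has the required type for every $N$. The zero solution has type $(\{0\},\{0\})$. \qed

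\medskip
\noindent{\bf Proof of Theorem \ref{thm3}.}
Let $p$ be a homogeneous invariant polynomial of positive degree. The entire function $p(\phi)$ equals $e^{-i\nu(\deg p)\theta}p(f(r))$, so it vanishes. Thus $\phi$ is nilpotent. By \eqref{boch} and Lemma \ref{growth}, $\Delta|\phi|^2\ge c_2|\phi|^4-4|\phi|^2$ for some $c_2>0$. The Keller-Osserman estimate \cite{O} shows that $\phi$ is bounded.

For $r>\nu$ put $\mathcal V=W(f)-|\alpha|^2/(4(r^2-\nu^2))$, so that $\Xi=(r^2-\nu^2)(c-\mathcal V)$ for every $c$. By \eqref{Xi},
\[
(r^2-\nu^2)\,r\mathcal V'=2r^2(W-\mathcal V)+\nu(r^2-\nu^2)|S|^2+\nu|[\alpha,f]|^2\ge0 .
\]
Hence $\mathcal V$ increases to a finite limit, which we take as $c$. Then $\Xi\ge0$ and $W(f)\ge c-o(1)$.

We claim that $c-W(f)\le\frac34|S(f)|^2$ for large $r$. There are three cases.
\begin{itemize}
\item Near a vacuum $e$ with $W(e)\ge c$, the claim follows from \eqref{tube}.
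\item For large $r$, $f$ avoids a fixed neighbourhood of the vacua with $W(e)<c$.
\item Away from the vacua, $|S|$ is bounded below, while $c-W(f)\le o(1)$.
\end{itemize}
Since $\nu\ge2$, formula \eqref{Xi} now gives, for large $r$,
\[
-r\Xi'\ge\tfrac14r^2|S|^2+\nu|[\alpha,f]|^2 .
\]
As $\Xi\ge0$, the integrals $\int^\infty|S|^2r\,dr$ and $\int^\infty|[\alpha,f]|^2r^{-1}dr$ converge. By \eqref{ode2} the energy is finite. \qed

\end{document}
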